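\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Minimal $L^2$ integrals and invariant distances]
{Minimal $L^2$ integrals and invariant distances on smooth pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this article, we determine the slowest possible boundary growth of the Bergman distance on smoothly bounded pseudoconvex domains in $\CC^n$, $n\geq3$. We construct such a domain on which the Bergman distance from a fixed point to the $\varepsilon$-neighborhood of the boundary has order $\log(1/\varepsilon)/\log\log(1/\varepsilon)$. Thus B\l ocki's lower bound is optimal, and a question of Diederich--Ohsawa has a negative answer. For every $n\geq3$, we also construct a smoothly bounded pseudoconvex domain in $\CC^n$ which is not Kobayashi complete.
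\end{abstract}

\maketitle

\section{Introduction}

A minimal $L^2$ integral is the least square norm of a holomorphic function with a prescribed jet. Guan--Zhou \cite{GZeff} used these integrals to make the strong openness property effective, and Guan \cite{G19} discovered their concavity along the sublevel sets of a plurisubharmonic function. Guan--Mi--Yuan \cite{GMY} proved the concavity on weakly pseudoconvex K\"ahler manifolds. From it they deduced when equality holds in the optimal extension of jets on open Riemann surfaces.

A basic use of this theory is to estimate biholomorphic invariants. Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with $C^2$ boundary, let $\delta$ be the Euclidean distance to $\partial\Omega$, and let $B_\Omega$ be the Bergman kernel on the diagonal. The extension theorem of Ohsawa--Takegoshi \cite{OT} gives $B_\Omega\geq c\,\delta^{-2}$, as in one variable. Its optimal version gives the inequality $\pi B_\Omega\geq c_\beta^2$ on open Riemann surfaces, where $c_\beta$ is the logarithmic capacity. This inequality was conjectured by Suita \cite{Su} and proved by B\l ocki \cite{Bl13} for planar domains and by Guan--Zhou \cite{GZ15} in general. B\l ocki--Zwonek \cite{BZ} extended it to all dimensions, with the Azukawa metric in the role of $c_\beta$ (see \cite{Ch26,Wa} for recent work).

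The Bergman kernel involves only $0$-jets. For the Bergman metric, which involves $1$-jets, and for the Azukawa metric, one would likewise want to know whether the boundary estimates of one variable persist. On a smoothly bounded planar domain, both metrics are comparable to $\delta^{-1}|dz|$, so both distances grow like $\log(1/\delta)$.

In the present article, we show that this fails in every dimension $n\geq3$. The Bergman distance can grow as slowly as the known $L^2$ estimates allow. The Azukawa metric, and even the larger Kobayashi metric, can be incomplete. Throughout, ``smooth'' means $C^\infty$.

\subsection{Optimal growth of the Bergman distance}
\

Let $\Omega\subset\CC^n$ be a bounded domain, and let $\|\cdot\|$ be the norm of $L^2(\Omega)$. For $P\in\Omega$ and $X\in\CC^n\setminus\{0\}$, consider the minimal $L^2$ integrals
\begin{align*}
J_0(P)&=\inf\{\|f\|^2:f\in\mathcal O(\Omega),\ f(P)=1\},\\
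J_1(P;X)&=\inf\{\|f\|^2:f\in\mathcal O(\Omega),\ f(P)=0,\ Xf(P)=1\}.
\end{align*}
Then $B_\Omega=1/J_0$, and the Bergman metric is given by
\begin{equation}\label{eq:metric}
b_\Omega(P;X)^2=\frac{J_0(P)}{J_1(P;X)}
=\frac{\sup\{|Xf(P)|^2:f(P)=0,\ \|f\|\leq1\}}{\sup\{|f(P)|^2:\|f\|\leq1\}},
\end{equation}
where $f$ ranges over holomorphic functions (see \cite{JP}). Denote the associated distance by $d_\Omega$, and fix $P_*\in\Omega$.

Assume that $\Omega$ is pseudoconvex with $C^2$ boundary. Ohsawa \cite{Oh} showed that $d_\Omega$ is complete. Diederich--Ohsawa \cite{DO} proved that $d_\Omega(P_*,P)\geq c\log\log(1/\delta(P))$ near $\partial\Omega$, and asked the following question (see also \cite{Bl05}).

\begin{Problem}[\cite{DO}]\label{pb:DO}
Does $d_\Omega(P_*,P)\geq c\log(1/\delta(P))$ hold near $\partial\Omega$ for some $c>0$?
\end{Problem}

The best general result is due to B\l ocki \cite{Bl05}: there is $c>0$ such that
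\begin{equation}\label{eq:Blocki}
d_\Omega(P_*,P)\geq c\,\frac{\log(1/\delta(P))}{\log\log(1/\delta(P))}
\end{equation}
for $P$ near $\partial\Omega$. Chen \cite{Ch17} extended \eqref{eq:Blocki} to domains of positive hyperconvexity index.

The mechanism behind these bounds can be seen from the concavity property. Let $G_\Omega$ be the pluricomplex Green function, and suppose that the sets $\{G_\Omega(\cdot,P)<-1\}$ and $\{G_\Omega(\cdot,Q)<-1\}$ are disjoint. Apply \cite[Theorem 1.2]{GMY} with trivial weight and gain to $\psi=2n(G_\Omega(\cdot,P)+G_\Omega(\cdot,Q))$. It yields a holomorphic $f$ with $f(P)=B_\Omega(P)^{1/2}$, $f(Q)=0$ and $\|f\|\leq e^{2n}$, and this forces $d_\Omega(P,Q)\geq e^{-2n}$. By estimates of Herbort \cite{He00} and B\l ocki \cite{Bl05}, $\delta$ varies on $\{G_\Omega(\cdot,P)<-1\}$ by at most a power of $\log(1/\delta(P))$. This loss produces the denominator in \eqref{eq:Blocki}.

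We prove that the denominator cannot be reduced.

\begin{Theorem}[Main theorem]\label{thm:Bergman}
For every $n\geq3$, there exists a smoothly bounded pseudoconvex domain $\Omega\subset\CC^n$ with the following property. For each $P_*\in\Omega$, there is $C>1$ such that
\[
\frac1C\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}
\leq\inf_{\delta(P)\leq\varepsilon}d_\Omega(P_*,P)
\leq C\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}
\]
for all sufficiently small $\varepsilon>0$. Moreover, $\Omega$ has a smooth defining function which is plurisubharmonic on a neighborhood of $\overline\Omega$.
\end{Theorem}

The first inequality is \eqref{eq:Blocki}. The second one gives a negative answer to Problem \ref{pb:DO}.

\begin{Remark}\label{rem:Green}
The same domain shows that a logarithmic loss in locating the sublevel sets of $G_\Omega$ is unavoidable. There are points $Q_j,Q_j'\in\Omega$ with $\delta(Q_j)\to0$ such that $G_\Omega(Q_j,Q_j')<-1$, $G_\Omega(Q'_j,Q_j)<-1$ and
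\[
\frac{\delta(Q_j)}{\delta(Q_j')}\geq c\,\frac{\log(1/\delta(Q_j))}{\log\log(1/\delta(Q_j))}.
\]
This is verified in Section \ref{sec:remark}.
\end{Remark}

The domain is a Hartogs domain, given near the relevant boundary points by
\[
\log|w|+\Phi(z)+|u_1g(z)|^2<0.
\]
The subharmonic function $\Phi$ has a narrow logarithmic well at each point $z=e^{-j}$, and $g$ has a simple zero there. Integration in $u_1$ produces the barely non-integrable weight $|z-e^{-j}|^{-2}$, truncated at a very small scale. The same effect causes the logarithmic factor in Herbort's example \cite{He83}. Here it allows a path through the $j$-th well to divide $\delta$ by $j$ at the cost of a bounded Bergman length.

\subsection{Incompleteness of the Kobayashi and Azukawa metrics}
\

Let $\Delta$ be the unit disc. The Kobayashi distance $k_\Omega$ is the largest distance on $\Omega$ for which all holomorphic maps $\Delta\to\Omega$ are $1$-Lipschitz with respect to the Poincar\'e distance. The Azukawa metric \cite{Az} is
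\[
A_\Omega(P;X)=\limsup_{\zeta\to0}\frac{\exp G_\Omega(P+\zeta X,P)}{|\zeta|}.
\]
It equals $c_\beta(P)|X|$ when $n=1$, and its integrated distance is at most $k_\Omega$ (see \cite{JP}). For these metrics, even completeness is a long-standing question.

\begin{Problem}[see \cite{JP}]\label{pb:K}
Is every smoothly bounded pseudoconvex domain in $\CC^n$ complete with respect to the Kobayashi distance?
\end{Problem}

The answer is affirmative for strongly pseudoconvex domains by Graham \cite{Gr}, and for domains of finite type in $\CC^2$ (see \cite{Ca}). Without smoothness it is negative. Rosay \cite{Ro} found a bounded taut domain which is not Kobayashi complete, and Jarnicki--Pflug \cite{JP91} found a balanced example with continuous Minkowski function. An example of Sibony (see \cite{JP}) has smooth boundary except at one point. In the smooth case, Forn\ae ss--Lee \cite{FL} showed that the Kobayashi metric in the normal direction can be $o(1/\delta)$ along a sequence of points.

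We answer Problem \ref{pb:K} as follows.

\begin{Theorem}\label{thm:Kobayashi}
For every $n\geq3$, there exists a smoothly bounded pseudoconvex domain $\Omega\subset\CC^n$ which is not Kobayashi complete. More precisely, the following statements hold:

$(1)$ $\Omega$ has a smooth defining function which is plurisubharmonic on a neighborhood of $\overline\Omega$, and $\partial\Omega$ is strongly pseudoconvex outside one circle;

$(2)$ there are points $P_j\in\Omega$, converging to a boundary point along a line segment, such that $\sum_jk_\Omega(P_j,P_{j+1})<+\infty$.
\end{Theorem}

The sequence $\{P_j\}$ is also a Cauchy sequence for every smaller distance, which gives the following corollary.

\begin{Corollary}
The Azukawa metric of the domain in Theorem \ref{thm:Kobayashi} is not complete.
\end{Corollary}

As in the non-smooth examples, we join the points $P_j$ by chains of analytic discs. The difficulty is smoothness, which requires $\delta(P_j)$ to decrease faster than every power of the size of the $j$-th chain. The new ingredient is Lemma \ref{l:block}. It arranges $q$ discs in a staircase, so that $\delta$ is divided by about $2^q$ while the scale is reduced only once.

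We are not aware of earlier answers to Problems \ref{pb:DO} and \ref{pb:K}. Our constructions need two complex tangential directions, and they do not decide either problem for $n=2$.

\section{Preparation}

This section collects the tools for the two constructions. We write $A\lesssim B$ if $A\leq CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The implied constants may depend on $n$ and on fixed auxiliary functions, but never on the indices $j,k$. Integrals are taken with respect to Lebesgue measure.

\subsection{$L^2$ method on planar domains}
\

We use H\"ormander's estimate in the following form.

\begin{Lemma}[{see \cite[Theorem 4.4.2]{Ho}}]\label{l:Hormander}
Let $\varphi$ be subharmonic on a domain $U\subset\CC$, and let $\int_U|h|^2e^{-\varphi}<+\infty$. Then $v_{\bar z}=h$ has a solution satisfying
\[
\int_U|v|^2e^{-\varphi}(1+|z|^2)^{-2}\leq\int_U|h|^2e^{-\varphi}.
\]
\end{Lemma}

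For $r>0$, put $D(r)=\{re^{-\zeta}:|\zeta|<3/4\}$. The next lemma localizes minimal $L^2$ integrals to $D(r)$ when the weight has enough curvature nearby.

\begin{Lemma}\label{l:local}
There are absolute constants $C_1,C_2$ with the following property. Let $U\supset D(r)$ be a planar domain. Let $\varphi$ be a smooth subharmonic function on $U$ such that $\varphi_{z\bar z}\geq C_1r^{-2}$ on $U\cap\{|z+r|<r/2\}$. Let $z_0=re^{-\zeta_0}$ with $|\zeta_0|\leq1/2$, and let $f\in\mathcal O(D(r))$. Then there is $\hat f\in\mathcal O(U)$ such that $\hat f(z_0)=f(z_0)$ and
\[
\int_U|\hat f|^2e^{-\varphi}\leq C_2\int_{D(r)}|f|^2e^{-\varphi}.
\]
\end{Lemma}

\begin{proof}
We may assume that the right side is finite and, by scaling, that $r=1$. Fix a smooth probability density $\sigma$ supported in $\{|z+1|<1/2\}$, and put $\beta=\sigma*\log|\cdot|$. Then $\beta_{z\bar z}=\pi\sigma/2$ and $e^{2\beta}\asymp1+|z|^2$ on $\CC$. With $C_1=3\pi\max\sigma$, the function
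\[
\varphi'=\varphi-6\beta+2\log|z-z_0|
\]
is subharmonic on $U$.

Fix $\eta\in C_c^\infty(D(1))$ with $\eta=1$ on $\{e^{-\zeta}:|\zeta|\leq5/8\}$. On the support of $\eta_{\bar z}$, the difference $\varphi'-\varphi$ is bounded uniformly in $z_0$. Lemma \ref{l:Hormander}, applied with $\varphi'$, gives a solution of $v_{\bar z}=f\eta_{\bar z}$ such that
\[
\int_U|v|^2e^{-\varphi}\,\frac{1+|z|^2}{|z-z_0|^2}\lesssim\int_{D(1)}|f|^2e^{-\varphi}.
\]
As $v$ is holomorphic near $z_0$, this implies $v(z_0)=0$. Since $|z-z_0|^2\lesssim1+|z|^2$, the function $\hat f=\eta f-v$ has the required properties.
\end{proof}

\subsection{Some properties of Hartogs domains}
\

Write points of $\CC^n$ as $(x,w)\in\CC^{n-1}\times\CC$. Let $F$ be a smooth plurisubharmonic function on $\{|x|<3\}$. Let $\lambda:\mathbb R\to[0,+\infty)$ be smooth, convex and nondecreasing, with $\lambda(0)=0$ and $\lambda(4)=1$. Put
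\begin{equation}\label{eq:Hartogs}
\rho=|w|^2e^{2F(x)}+\lambda(|x|^2)-1,\qquad
\Omega(F,\lambda)=\{|x|<3,\ \rho<0\}.
\end{equation}

\begin{Lemma}\label{l:Hartogs}
$\Omega(F,\lambda)$ is a smoothly bounded pseudoconvex domain, and $\rho$ is a plurisubharmonic defining function. The function $\rho$ is strictly plurisubharmonic wherever $\lambda'(|x|^2)>0$. At the points where $\lambda(|x|^2)=0$ and $0<-\log|w|-F(x)\leq1$, we have
\[
\delta(x,w)\asymp-\log|w|-F(x).
\]
\end{Lemma}

\begin{proof}
By convexity, $\lambda(t)<1$ if and only if $t<4$, and $\lambda'(4)>0$. Hence $\Omega(F,\lambda)$ is fibered in discs centered at $w=0$ over the ball $\{|x|<2\}$, so it is bounded and connected.

Suppose that $\rho(x,w)=0$. If $w\neq0$, then $\rho_w\neq0$. If $w=0$, then $|x|=2$ and $d\rho=\lambda'(4)\,d|x|^2\neq0$. Thus the boundary is smooth, and $\delta\asymp-\rho$ on the domain. This gives the last assertion. Finally, the Levi form of $\rho$ on a vector $(X',X_n)$ is at least
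\[
e^{2F}|X_n+2w\,\partial F(X')|^2+\lambda'(|x|^2)|X'|^2.\qedhere
\]
\end{proof}

The next lemma measures the loss of plurisubharmonicity caused by cutting off a holomorphic function.

\begin{Lemma}\label{l:Levi}
Let $g:\CC\to\CC$ be smooth, and put $\Gamma=|g_zg_{\bar z}|+|gg_{z\bar z}|$.

$(1)$ The Levi form of $|u_1g(z)|^2$ on $X=\alpha\partial_z+\beta\partial_{u_1}$ is at least $-2|u_1|^2\Gamma|\alpha|^2$.

$(2)$ For every $k>0$, we have $\partial_z\partial_{\bar z}\log(1+k|g|^2)\geq-2k\Gamma$.
\end{Lemma}

\begin{proof}
Put $v=u_1g$. The Levi form in $(1)$ equals $|Xv|^2+|\bar Xv|^2+2\re(\bar v\,X\bar Xv)$, where
\[
Xv=\alpha u_1g_z+\beta g,\qquad \bar Xv=\bar\alpha u_1g_{\bar z},\qquad
X\bar Xv=|\alpha|^2u_1g_{z\bar z}+\bar\alpha\beta g_{\bar z}.
\]
Using $|\beta g|\leq|Xv|+|\alpha u_1g_z|$, we get $|v\,X\bar Xv|\leq|Xv||\bar Xv|+|\alpha u_1|^2\Gamma$. This proves $(1)$.

Put $Q=|g|^2$ and $m=|g_z|+|g_{\bar z}|$. Then $|Q_z|^2\leq Qm^2$ and $Q_{z\bar z}\geq m^2-2\Gamma$. Therefore
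\[
\partial_z\partial_{\bar z}\log(1+kQ)=\frac{k}{1+kQ}\Big(Q_{z\bar z}-\frac{k|Q_z|^2}{1+kQ}\Big)
\geq\frac{k(Q_{z\bar z}-m^2)}{1+kQ}\geq-2k\Gamma.\qedhere
\]
\end{proof}

\subsection{A result used in the proof of Theorem \ref{thm:Kobayashi}}
\

For $Z=(Z_1,Z_2)\in\CC^2$, put $|Z|_\infty=\max(|Z_1|,|Z_2|)$. For integers $j\geq1$, put $q_j=\lfloor(\log j)^2\rfloor$.

\begin{Lemma}\label{l:block}
Let $j$ be sufficiently large, and write $q=q_j$. There exist a smooth plurisubharmonic function $v_j$ on $\CC^2$, complex affine maps
\[
\gamma_0,\dots,\gamma_q:\Delta\to\{|Z|_\infty<2j^2\},
\]
and points $p_0=0,p_1,\dots,p_{q+1}$ such that the following statements hold:

$(1)$ $p_i,p_{i+1}\in\gamma_i(\{|\alpha|\leq j^{-2}\})$ for $0\leq i\leq q$, and $\gamma_0(\Delta)\subset\{Z_2=0\}$;

$(2)$ $v_j$ is pluriharmonic on $\{|Z|_\infty<1/4\}$, and $v_j(0)=0$;

$(3)$ $v_j(Z_1,0)\leq6\log j$ for $|Z_1|\leq j^5$;

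$(4)$ $v_j\leq-j^{1/2}$ on $\gamma_i(\Delta)$ for $1\leq i\leq q$, and $v_j(p_{q+1})\leq-2^{q-1}j^{3/2}$;

$(5)$ $v_j(Z)\leq C\,2^qj^{1/2}(\log j)^6\log(j+|Z|_\infty)$ on $\CC^2$;

$(6)$ for each $\nu\geq0$, the derivatives of $v_j$ of order $\nu$ are bounded in modulus by $C_\nu e^{(\nu+5)j}(1+|Z|_\infty)^5$.

\noindent The constants $C$ and $C_\nu$ are independent of $j$.
\end{Lemma}

The proof is an explicit construction with polynomials, given in the appendix.

\section{Proofs of Theorem \ref{thm:Bergman} and Remark \ref{rem:Green}}

In this section, we write $x=(z,u)\in\CC\times\CC^{n-2}$, and $u_1$ denotes the first coordinate of $u$.

\subsection{Construction of the domain}
\

Write $z=e^{-\xi}$ with $|\im\xi|\leq\pi$, and put $s=\re\xi=\log(1/|z|)$. Using principal branches, define
\[
E(\xi)=\exp\big(-\xi\sqrt{\log\xi}\,\big),\qquad\re\xi>1.
\]
On $\{s\geq2,\ |\im\xi|\leq4\}$ we have
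\begin{equation}\label{eq:E}
E'/E=O(\sqrt{\log s}),\qquad \log|E(\xi)|=-s\sqrt{\log s}+O(\sqrt{\log s}).
\end{equation}
Thus $E(j)$ tends to zero faster than every $e^{-Cj}$, but much more slowly than $1/j!$.

Put $S=\{s\geq4,\ |\im\xi|\leq2\}$. Let $\kappa(\xi)$ be a smooth function, bounded together with all its derivatives, which equals $1$ on $S$ and is supported in $\{s\geq3,\ |\im\xi|\leq3\}$. Define
\[
g(z)=\kappa(\xi)\sin(\pi\xi)E(\xi),
\]
extended by zero. By \eqref{eq:E} and the Cauchy estimates, the derivatives of order $\nu$ of $g$ with respect to $z,\bar z$ are bounded by
\[
C_\nu\exp\big(\nu s-s\sqrt{\log s}+C\sqrt{\log s}\big).
\]
Hence $g$ is smooth on $\CC$. The function $\Gamma$ of Lemma \ref{l:Levi} vanishes on $S\cup\{s\leq3\}$, and the same bound gives $\Gamma\lesssim E(s)$ for $s\geq3$.

Let $\kappa_0(\xi)\geq0$ be a smooth $2\pi i$-periodic function, bounded together with all its derivatives. We require, for $|\im\xi|\leq\pi$, that
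\[
\kappa_0=1\ \text{ on }\{s\geq3\}\setminus S,\qquad
\kappa_0=0\ \text{ on }\{s\leq2\}\cup\{s\geq5,\ |\im\xi|\leq1\}.
\]
Put $\mu_0(z)=C_0\kappa_0(\xi)E(s)$, extended by zero, where $C_0\geq1$ is so large that $\mu_0\geq18\Gamma$. Then $\mu_0\in C_c^\infty(\CC)$.

Next we introduce the wells. Fix a smooth convex function $\chi$ on $\mathbb R$ with $\chi(t)=\max(t,0)$ for $|t|\geq1$. For $j\geq6$, put
\[
\ell_j(\zeta)=\chi(\log|\zeta|+j)-j.
\]
This is a smooth radial subharmonic function on $\CC$. It satisfies
\begin{equation}\label{eq:ell}
\begin{gathered}
\ell_j=-j\ \text{ for }|\zeta|\leq e^{-j-1},\qquad
\ell_j=\log|\zeta|\ \text{ for }|\zeta|\geq e^{-j+1},\\
\max(\log|\zeta|,-j)\leq\ell_j\leq0\ \text{ for }|\zeta|\leq1.
\end{gathered}
\end{equation}
On $D_j:=D(e^{-j})$ we use the coordinate $\zeta=\xi-j$, so that $D_j=\{|\zeta|<3/4\}$. Put
\[
\mu_j=\frac1{j!}\,\partial_z\partial_{\bar z}\ell_j(\zeta)\ \text{ on }D_j,
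\qquad\mu_j=0\ \text{ outside }D_j.
\]
Then $\mu_j\geq0$ is supported in $\{|\zeta|\leq e^{-j+1}\}$, and its $C^\nu$ norm in $z$ is at most $C_\nu e^{2(\nu+2)j}/j!$. Therefore $\mu=\mu_0+\sum_{j\geq6}\mu_j$ belongs to $C_c^\infty(\CC)$. Its potential
\[
\Phi=\frac2\pi\,\mu*\log|\cdot|
\]
is smooth, and $\Phi_{z\bar z}=\mu$. Since $\mu=\mu_j$ on $D_j$, there is a holomorphic function $h_j$, unique up to an imaginary constant, such that
\begin{equation}\label{eq:hj}
\Phi=\frac{\ell_j(\zeta)}{j!}+\re h_j(\zeta)\qquad\text{on }D_j.
\end{equation}

By Lemma \ref{l:Levi} and the inequality $\mu\geq18\Gamma$, the function
\[
F(z,u)=\Phi(z)+|u_1g(z)|^2
\]
is plurisubharmonic on $\{|x|<3\}$. Choose $\lambda$ in \eqref{eq:Hartogs} with $\lambda=0$ on $(-\infty,1]$, and let $\Omega=\Omega(F,\lambda)$. By Lemma \ref{l:Hartogs}, this is a smoothly bounded domain with a plurisubharmonic defining function.

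\subsection{Estimates for the minimal $L^2$ integrals}
\

For integers $k\geq1$, put $\varphi_k=2k\Phi+\log(1+k|g|^2)$. Lemma \ref{l:Levi} gives
\begin{equation}\label{eq:curv}
(\varphi_k)_{z\bar z}\geq2k\mu_0-2k\Gamma\geq k\mu_0.
\end{equation}
We first reduce the estimates to one variable.

\begin{Lemma}\label{l:reduce}
Let $f\in\mathcal O(\Omega)$, and write $f(z,0,w)=\sum_{k\geq1}f_k(z)w^{k-1}$. Then
\[
\|f\|^2\gtrsim\sum_{k\geq1}\frac1k\int_{\{|z|<1/2\}}|f_k|^2e^{-\varphi_k}.
\]
If $f$ does not depend on $u$, then
\[
\|f\|^2\lesssim\sum_{k\geq1}\frac1k\int_{\{|z|<2\}}|f_k|^2e^{-\varphi_k}.
\]
\end{Lemma}

\begin{proof}
The map $u\mapsto\tau u$ sends $\Omega$ into itself when $|\tau|\leq1$. Hence $f(z,0,w)$ is the mean of the functions $f(z,e^{i\theta}u,w)$, and its norm is at most $\|f\|$. So we may assume that $f$ does not depend on $u$. Integration in $w$ gives
\[
\|f\|^2=\sum_{k\geq1}\frac\pi k\int_{\{|z|<2\}}|f_k|^2e^{-2k\Phi}V_k,
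\]
where
\[
V_k(z)=\int_{\{|u|^2<4-|z|^2\}}e^{-2k|u_1g(z)|^2}\big(1-\lambda(|z|^2+|u|^2)\big)^k.
\]
For each fixed $a>0$, we have $\int_{\{|u_1|<a\}}e^{-2k|u_1g|^2}\asymp(1+k|g|^2)^{-1}$. Taking $a=2$ gives $V_k\lesssim(1+k|g|^2)^{-1}$. For $|z|<1/2$, we restrict the integral to the points $u=(u_1,u')$ with $|u_1|,|u'|<1/2$, where $\lambda=0$. This gives the reverse inequality.
\end{proof}

From now on, $j$ is sufficiently large. Define $N$ and $L$ by
\[
N=(j-1)!,\qquad e^{2L}=NE(j)^2.
\]
Then $L\sim\frac12j\log j$, and in particular $L\geq2(j+1)$. For $|\zeta|<3/4$ and $t>0$, let
\[
P(\zeta,t)=\big(e^{-j-\zeta},\,0,\,e^{-t-h_j(\zeta)}\big).
\]
By \eqref{eq:ell} and \eqref{eq:hj}, at this point
\begin{equation}\label{eq:depth}
-\log|w|-F=t-\frac{\ell_j(\zeta)}{j!}>0,
\end{equation}
so $P(\zeta,t)\in\Omega$. For $f\in\mathcal O(\Omega)$ and $(z,0,w)=P(\zeta,t)$, put
\[
\tilde f(\zeta,t)=\frac{zw}{E(j+\zeta)}f(z,0,w)=\sum_{k\geq1}\tilde f_k(\zeta)e^{-kt},
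\qquad
\tilde f_k(\zeta)=\frac{ze^{-kh_j(\zeta)}}{E(j+\zeta)}f_k(z).
\]
Changing variables and using \eqref{eq:hj}, we obtain
\begin{equation}\label{eq:change}
\int_{D_j}|f_k|^2e^{-\varphi_k}=\int_{\{|\zeta|<3/4\}}|\tilde f_k|^2e^{-2k\ell_j/j!}\,W_k,
\end{equation}
where the left integral is in $z$, the right integral is in $\zeta$, and
\[
W_k(\zeta)=\frac1{|E(j+\zeta)|^{-2}+k|\sin\pi\zeta|^2}.
\]

Put $\omega(\zeta)=(|\zeta|^2+e^{-2L})^{-1}$. We claim that $W_N\asymp\omega/N$ for $|\zeta|<3/4$. Indeed, $|\sin\pi\zeta|\asymp|\zeta|$ there. If $|\zeta|\leq1/j$, then $|E(j+\zeta)|\asymp E(j)$ by \eqref{eq:E}. If $|\zeta|>1/j$, then both $N^{-1}|E(j+\zeta)|^{-2}$ and $e^{-2L}$ are smaller than $|\zeta|^2$. This proves the claim. Together with the definition of $W_k$, it yields
\begin{equation}\label{eq:W}
\frac{\omega}{k+N}\lesssim W_k\lesssim\frac1{k|\zeta|^2}\quad(k\geq1),
\qquad W_k\lesssim\frac\omega N\quad(k\geq N).
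\end{equation}

The following lemma contains the estimates for $J_1$ and $J_0$.

\begin{Lemma}\label{l:J}
Let $|\zeta|\leq1/2$ and $1/j!\leq t\leq2/N$. Put $A_0=N^3/L$ and $A_1=t^{-3}$. Every $f\in\mathcal O(\Omega)$ with $\|f\|\leq1$ satisfies
\begin{align}
|\partial_\zeta\tilde f(\zeta,t)|^2&\lesssim A_1,\label{eq:up1}\\
|\zeta\,\partial_\zeta\tilde f(\zeta,t)-\tilde f(\zeta,t)|^2&\lesssim A_0+A_1|\zeta|^4,\label{eq:up2}\\
|\partial_t\tilde f(0,t)|^2&\lesssim N^2A_0.\label{eq:up3}
\end{align}
Moreover,
\begin{equation}\label{eq:low}
\sup_{\|f\|\leq1}|\tilde f(\zeta,t)|^2\gtrsim A_0+A_1|\zeta|^2.
\end{equation}
\end{Lemma}

\begin{proof}
Write $\tilde f_k(\zeta)=\sum_{\nu\geq0}a_{k\nu}\zeta^\nu$. The weight $e^{-2k\ell_j/j!}\omega$ is radial and at least $1$ on $\{|\zeta|<3/4\}$. Hence the monomials are orthogonal for it, and the square norm of $\zeta^\nu$ is at least
\[
\frac{\pi}{\nu+1}\Big(\frac34\Big)^{2\nu+2}\gtrsim\Big(\frac23\Big)^{2\nu}.
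\]
The constant function has a much larger norm. By \eqref{eq:ell},
\[
\int_{\{|\zeta|<e^{-j-1}\}}e^{-2k\ell_j/j!}\omega
=\pi e^{2k/N}\log\big(1+e^{2L-2j-2}\big)\geq Le^{2k/N}.
\]
Thus Lemma \ref{l:reduce}, \eqref{eq:change} and \eqref{eq:W} give
\begin{equation}\label{eq:coeff}
\sum_{k\geq1}\frac1{k(k+N)}\Big(Le^{2k/N}|a_{k0}|^2+\sum_{\nu\geq1}(2/3)^{2\nu}|a_{k\nu}|^2\Big)\lesssim1.
\end{equation}
Since $Nt\leq2$, we have
\begin{gather*}
\sum_{k\geq1}k(k+N)e^{-2kt}\lesssim A_1,\\
\frac1L\sum_{k\geq1}k(k+N)e^{-2k/N}\lesssim A_0,\qquad
\frac1L\sum_{k\geq1}k^3(k+N)e^{-2k/N}\lesssim N^2A_0.
\end{gather*}
We apply the Cauchy--Schwarz inequality and \eqref{eq:coeff} to the three series
\[
\sum_{k,\nu}\nu a_{k\nu}\zeta^{\nu-1}e^{-kt},\qquad
\sum_{k,\nu}(\nu-1)a_{k\nu}\zeta^{\nu}e^{-kt},\qquad
\sum_{k}ka_{k0}e^{-kt}.
\]
The first has no terms with $\nu=0$, and the second has no terms with $\nu=1$. The sums over $\nu$ converge uniformly because $\frac32|\zeta|\leq\frac34$. This proves \eqref{eq:up1}, \eqref{eq:up2} and \eqref{eq:up3}.

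Now we prove \eqref{eq:low} at a point $(\zeta_0,t)$. Let $k\geq N/8$. On the disc $\{|z+e^{-j}|<e^{-j}/2\}$ we have $\kappa_0=1$ and $s\leq j+1$. So \eqref{eq:curv} gives there
\[
(\varphi_k)_{z\bar z}\geq\tfrac18NE(j+1)\geq C_1e^{2j}.
\]
Hence Lemma \ref{l:local} applies to $\varphi_k$, with $U=\{|z|<2\}$ and $r=e^{-j}$.

Let $p$ be a nonzero polynomial in $\zeta$, and let $f_k\in\mathcal O(D_j)$ be the function with $\tilde f_k=p$. Let $\hat f_k$ be given by Lemma \ref{l:local} at $z_0=e^{-j-\zeta_0}$, and put $f^{(k)}=\hat f_k(z)w^{k-1}$. By Lemma \ref{l:reduce} and \eqref{eq:change},
\begin{equation}\label{eq:test}
\widetilde{f^{(k)}}(\zeta_0,t)=p(\zeta_0)e^{-kt},\qquad
\|f^{(k)}\|^2\lesssim\frac1k\int_{\{|\zeta|<3/4\}}|p|^2e^{-2k\ell_j/j!}W_k.
\end{equation}
Functions $f^{(k)}$ with different $k$ are orthogonal. So the supremum in \eqref{eq:low} is at least the sum over $k$ of the quotients $|p(\zeta_0)|^2e^{-2kt}/\|f^{(k)}\|^2$.

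First take $p=1$ and $N\leq k\leq2N$. Then $kt\leq4$ and $e^{-2k\ell_j/j!}\leq e^4$. As the integral of $\omega$ is $O(L)$, \eqref{eq:W} and \eqref{eq:test} give $\|f^{(k)}\|^2\lesssim L/N^2$. The sum of the quotients is therefore $\gtrsim N^3/L=A_0$.

Next, if $\zeta_0\neq0$, take $p=\zeta$ and $1/(4t)\leq k\leq1/(2t)$. Then $N/8\leq k\leq j!/2$, so $e^{-2k\ell_j/j!}\leq|\zeta|^{-1}$ by \eqref{eq:ell}. Hence \eqref{eq:W} and \eqref{eq:test} give $\|f^{(k)}\|^2\lesssim k^{-2}$. The sum of the quotients is $\gtrsim t^{-3}|\zeta_0|^2=A_1|\zeta_0|^2$. This proves \eqref{eq:low}.
\end{proof}

\subsection{A proof of Theorem \ref{thm:Bergman}}
\

The functions $\tilde f$ and $f\circ P$ differ by a nonvanishing smooth factor which does not depend on $f$. This factor cancels in the quotient \eqref{eq:metric}, because the numerator involves only functions vanishing at the point.

Let $(\zeta,t)$ be as in Lemma \ref{l:J}, and put $\tau=(A_0/A_1)^{1/2}$. By \eqref{eq:up1}, \eqref{eq:up2} and \eqref{eq:low},
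\[
b_\Omega(P;\partial_\zeta P)^2\lesssim
\min\Big(\frac{A_1}{A_0},\ \frac{A_0+A_1|\zeta|^4}{A_1|\zeta|^4}\Big),
\]
and therefore
\[
b_\Omega(P;\partial_\zeta P)\lesssim1+\min\Big(\frac1\tau,\frac{\tau}{|\zeta|^2}\Big).
\]
The integral of $\min(1/\tau,\tau/\zeta^2)$ over $\zeta\in\mathbb R$ equals $4$, whatever $\tau$ is. Consequently,
\begin{equation}\label{eq:horizontal}
d_\Omega\big(P(0,t),P(\pm\tfrac12,t)\big)\lesssim1\qquad\text{for }t\in[1/j!,\,2/N].
\end{equation}
By \eqref{eq:up3} and \eqref{eq:low}, we have $b_\Omega(P;\partial_tP)\lesssim N$ when $\zeta=0$. Thus
\begin{equation}\label{eq:vertical}
d_\Omega\big(P(0,t),P(0,t')\big)\lesssim1\qquad\text{for }t,t'\in[1/j!,\,2/N].
\end{equation}

For all large $j$, we now choose inductively points $P_j=(e^{-j-1/2},0,w_j)$ such that
\begin{equation}\label{eq:Pj}
-\log|w_j|-\Phi(e^{-j-1/2})=\frac{1+\log2}{j!}.
\end{equation}
The first point is arbitrary subject to \eqref{eq:Pj}. Suppose that $P_{j-1}$ has been chosen. By \eqref{eq:depth}, we can choose the imaginary constant in $h_j$ so that
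\[
P_{j-1}=P(-\tfrac12,t'),\qquad t'=\frac{1+\log2}{N}-\frac{\log2}{j!}\in\Big[\frac1N,\frac2N\Big].
\]
Put $P_j=P(\frac12,1/j!)$, which satisfies \eqref{eq:Pj}. We pass from $P_{j-1}$ to $P_j$ through $P(0,t')$ and $P(0,1/j!)$. Then \eqref{eq:horizontal} and \eqref{eq:vertical} give $d_\Omega(P_{j-1},P_j)\lesssim1$. Together with Lemma \ref{l:Hartogs}, this shows that
\[
d_\Omega(P_*,P_j)\leq Cj,\qquad\delta(P_j)\asymp\frac1{j!}.
\]

Given a small $\varepsilon>0$, let $j$ be the first index with $\delta(P_j)\leq\varepsilon$. Then
\[
\log(1/\varepsilon)\geq\log\big((j-1)!\big)-C\gtrsim j\log j,
\]
so $j\lesssim\log(1/\varepsilon)/\log\log(1/\varepsilon)$. This proves the upper bound in Theorem \ref{thm:Bergman}. The lower bound follows from \eqref{eq:Blocki}. \qed

\subsection{A proof of Remark \ref{rem:Green}}\label{sec:remark}
\

Put $Q_j=P(0,1/j!)$ and $Q_j'=P(\frac14,1/j!)$. The map $\zeta\mapsto P(\zeta,1/j!)$ is holomorphic from $\{|\zeta|<3/4\}$ to $\Omega$. The Green function does not increase under holomorphic maps, so both $G_\Omega(Q_j,Q_j')$ and $G_\Omega(Q_j',Q_j)$ are at most $\log\frac13<-1$. By \eqref{eq:depth} and Lemma \ref{l:Hartogs}, $\delta(Q_j)\asymp j/j!$ and $\delta(Q_j')\asymp1/j!$. The remark follows. \qed

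\section{Proof of Theorem \ref{thm:Kobayashi}}

In this section, $Z\in\CC^2$ denotes the first two coordinates of $x\in\CC^{n-1}$. We identify $Z$ with $(Z,0)\in\CC^{n-1}$.

\subsection{Construction of the domain}
\

Put
\[
r_j=8^{-j}(j!)^{-2},\qquad c_j=\prod_{l=1}^j2^{-q_l}l^{-1/4}.
\]
Then
\begin{equation}\label{eq:rates}
\log(1/r_j)\asymp j\log j,\qquad\log(1/c_j)\asymp j(\log j)^2.
\end{equation}
Let $v_j$, $j\geq j_0$, be the functions of Lemma \ref{l:block}. Define
\[
\phi_j(Z)=c_jv_j(Z/r_j),\qquad F(x)=\sum_{j\geq j_0}\phi_j(Z).
\]
By Lemma \ref{l:block}\,(6), the derivatives of $\phi_j$ of order $\nu$ are bounded on $\{|Z|<3\}$ by $c_j\exp(C_\nu j\log j)$. By \eqref{eq:rates}, these bounds are summable for each $\nu$. Hence $F$ is smooth and plurisubharmonic on $\{|x|<3\}$, and $F(0)=0$.

Let $\lambda(t)=0$ for $t\leq0$ and $\lambda(t)=a\int_0^te^{-1/s}ds$ for $t>0$, where $a$ is chosen so that $\lambda(4)=1$. Let $\Omega=\Omega(F,\lambda)$. By Lemma \ref{l:Hartogs}, statement $(1)$ of Theorem \ref{thm:Kobayashi} holds, with the circle $\{x=0,\ |w|=1\}$. We can write
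\[
\Omega=\{|x|<2,\ \log|w|+F(x)+\theta(x)<0\},\qquad
\theta(x)=-\tfrac12\log\big(1-\lambda(|x|^2)\big).
\]
Note that $0\leq\theta(x)\lesssim e^{-1/|x|^2}$ for $|x|\leq1$.

\subsection{A Cauchy sequence tending to the boundary}
\

Let $j$ be sufficiently large, and put
\[
t_j=7c_{j-1}\log(j-1),\qquad P_j=(0,e^{-t_j})\in\Omega.
\]
The sequence $t_j$ decreases to $0$, so $P_j$ tends to $(0,1)\in\partial\Omega$ along a line segment. We estimate $k_\Omega(P_j,P_{j+1})$.

First we remove the terms $\phi_m$ with $m<j$ by a change of variables. Put
\[
U_j=\{|Z|_\infty<r_{j-1}/4\}=\{|Z|_\infty<2j^2r_j\}.
\]
By Lemma \ref{l:block}\,(2), there is $H_j\in\mathcal O(U_j)$ with $H_j(0)=0$ and $\re H_j=\sum_{j_0\leq m<j}\phi_m$. Put
\[
F_j=\theta+\sum_{m\geq j}\phi_m,\qquad
\Omega_j=\{(Z,\sigma)\in U_j\times\CC:\re\sigma+F_j(Z)<0\}.
\]
The holomorphic map
\[
\Psi_j(Z,\sigma)=\big(Z,\,e^{\sigma-H_j(Z)}\big)
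\]
sends $\Omega_j$ into $\Omega$, and $\Psi_j(0,-t_j)=P_j$, $\Psi_j(0,-t_{j+1})=P_{j+1}$.

Next we bound the terms of $F_j$ other than $\phi_j$. By Lemma \ref{l:block}\,(5) and \eqref{eq:rates}, for $m\geq j+2$ we have on $U_j$
\[
\phi_m\leq Cc_{m-1}m^{5/4}(\log m)^7\leq m^2c_{m-1}\leq m^{-3}c_j.
\]
The last step uses $c_{m-1}\leq2^{-q_{m-1}}c_j\leq m^{-5}c_j$. Also $\theta\leq C\exp(-r_{j-1}^{-2})\leq c_j/2$ on $U_j$. Hence
\begin{equation}\label{eq:tail}
\theta+\sum_{m\geq j+2}\phi_m\leq c_j\qquad\text{on }U_j.
\end{equation}
For $Z\in U_j$, we have $|Z/r_{j+1}|_\infty<16j^2(j+1)^2\leq(j+1)^5$. Statements (5) and (3) of Lemma \ref{l:block} therefore give
\begin{align}
\phi_{j+1}&\leq Cc_j\,j^{1/4}(\log j)^7\leq\tfrac12c_j\,j^{1/2}&&\text{on }U_j,\label{eq:next1}\\
\phi_{j+1}&\leq6c_{j+1}\log(j+1)\leq c_j&&\text{on }U_j\cap\{Z_2=0\}.\label{eq:next2}
\end{align}

Let $q=q_j$, and let $\gamma_i$ and $p_i$ be the discs and points of Lemma \ref{l:block} for the index $j$. The discs $r_j\gamma_i(\Delta)$ lie in $U_j$. On $r_j\gamma_0(\Delta)$, statement (3), \eqref{eq:tail} and \eqref{eq:next2} give
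\[
F_j\leq c_j(6\log j+2)<t_{j+1}.
\]
On $r_j\gamma_i(\Delta)$ with $1\leq i\leq q$, statement (4), \eqref{eq:tail} and \eqref{eq:next1} give
\[
F_j\leq c_j\big(-\tfrac12j^{1/2}+1\big)<t_{j+1}.
\]
Thus, for $t\in\{t_j,t_{j+1}\}$ and $0\leq i\leq q$, the map $\alpha\mapsto\Psi_j(r_j\gamma_i(\alpha),-t)$ sends $\Delta$ into $\Omega$. The Poincar\'e diameter of $\{|\alpha|\leq j^{-2}\}$ is $2\tanh^{-1}(j^{-2})\leq4j^{-2}$. By statement (1), we obtain
\begin{equation}\label{eq:chain}
k_\Omega\big(\Psi_j(0,-t),\Psi_j(r_jp_{q+1},-t)\big)\leq\frac{4(q_j+1)}{j^2}
\qquad\text{for }t\in\{t_j,t_{j+1}\}.
\end{equation}

Finally, we change the level over the last point of the chain, where $F_j$ is very negative. By statement (4), \eqref{eq:tail} and \eqref{eq:next1},
\[
F_j(r_jp_{q+1})\leq-c_j2^{q-1}j^{3/2}+c_j\,j^{1/2}\leq-\Lambda_j,
\]
where $\Lambda_j=\frac14c_j2^qj^{3/2}=\frac14c_{j-1}j^{5/4}$. So $\sigma\mapsto\Psi_j(r_jp_{q+1},\sigma)$ maps the half-plane $\{\re\sigma<\Lambda_j\}$ into $\Omega$. The Poincar\'e distance between $-t_j$ and $-t_{j+1}$ in this half-plane is
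\begin{equation}\label{eq:level}
\frac12\log\frac{\Lambda_j+t_j}{\Lambda_j+t_{j+1}}\leq\frac{t_j}{2\Lambda_j}\leq\frac{14\log j}{j^{5/4}}.
\end{equation}

We go out along the chain at level $-t_j$, change the level, and return at level $-t_{j+1}$. By \eqref{eq:chain} and \eqref{eq:level},
\[
k_\Omega(P_j,P_{j+1})\leq\frac{8((\log j)^2+1)}{j^2}+\frac{14\log j}{j^{5/4}}.
\]
The right side is summable. This proves statement $(2)$ of Theorem \ref{thm:Kobayashi}. In particular, $\{P_j\}$ is a Cauchy sequence for $k_\Omega$ without a limit in $\Omega$. \qed

\section{Appendix: proof of Lemma \ref{l:block}}

We work in the translated coordinates $z=(z_1,z_2)=Z+(1,1)$. Put $R=j^2$. All inequalities below are asserted for sufficiently large $j$. Note that $\log R=o(q)$, and that every power of $q$ is $O(j^{1/10})$.

\

\emph{Step 1: The discs.}

\

Let $\tau_i=z_1$ for even $i$, and $\tau_i=z_2$ for odd $i$. Put
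\[
s_{-1}=1,\qquad s_i=R^{-2i}\quad(0\leq i\leq q-1),\qquad s_q=0.
\]
For $0\leq i\leq q$, let $L_i$ be the complex line $\{\tau_{i+1}=s_i\}$, on which $\tau_i$ is a coordinate. These lines are alternately horizontal and vertical, and $L_0=\{z_2=1\}=\{Z_2=0\}$.

Let $\gamma_i(\alpha)$ be the point of $L_i$ with $\tau_i=Rs_{i-1}\alpha$, and put $\Delta_i=\gamma_i(\Delta)$. Then $\Delta_i\subset\{|z|_\infty<R\}\subset\{|Z|_\infty<2j^2\}$. Put $p_i=\gamma_i(1/R)$ for $0\leq i\leq q$, and let $p_{q+1}=\gamma_q(0)$ be the point $z=0$.

The point $p_0$ is $z=(1,1)$, that is, $Z=0$. For $i<q$, the point $p_{i+1}$ has $\tau_{i+1}=s_i$ and $\tau_i=s_{i+1}\leq s_{i-1}$, so it belongs to $\gamma_i(\{|\alpha|\leq1/R\})$. This proves statement (1).

We also note that
\begin{equation}\label{eq:small}
|\tau_{l+1}/s_l|\leq R^{-3}\qquad\text{on }\Delta_i,\quad\text{if }0\leq l\leq i-2.
\end{equation}
Indeed, if $i-l$ is even, then $\tau_{l+1}=\tau_{i+1}=s_i\leq R^{-4}s_l$. If $i-l$ is odd, then $l\leq i-3$ and $|\tau_{l+1}|=|\tau_i|<Rs_{i-1}\leq R^{-3}s_l$.

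\

\emph{Step 2: The polynomials.}

\

Define
\begin{gather*}
f_0=\frac{z_1-s_1}{1-s_1},\qquad f_1=z_2,\\
f_i=1-(1-z_2)^{q^3}\prod_{l=1}^{i-1}\Big(1-\frac{\tau_{l+1}}{s_l}\Big)\qquad(2\leq i\leq q).
\end{gather*}
These polynomials have the following properties, for all $0\leq i\leq q$:
\begin{itemize}
\item[(a)] $f_m=1$ on $L_i$ if $m>i$. Moreover, $f_i(p_0)=1$ and $f_q(p_{q+1})=0$.
\item[(b)] $|f_m|\leq R^{-5/2}$ on $\Delta_i$ if $1\leq m<i$. Moreover, $f_0=0$ on $\Delta_1$, and $|f_0|\leq1/2$ on $\Delta_i$ if $i\geq2$.
\item[(c)] $|f_i|\leq3R$ on $\Delta_i$.
\item[(d)] $|f_i-1|\leq1/2$ on $\{|Z|_\infty\le1/4\}$.
\item[(e)] $|f_i|\leq(j+|Z|_\infty)^{2q^3}$ on $\CC^2$.
\end{itemize}

Property (a) and the assertions about $f_0$ and $f_1$ follow directly from the definitions and \eqref{eq:small}. For the other polynomials, note that $1-z_2=1-\tau_1/s_0$. By \eqref{eq:small}, a product of at most $q^3+q$ factors $1-\tau_{l+1}/s_l$ with $l\leq i-2$ differs from $1$ on $\Delta_i$ by at most
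\[
2(q^3+q)R^{-3}\leq R^{-5/2}.
\]
This proves (b). The only remaining factor of $1-f_i$ is $1-\tau_i/s_{i-1}$, whose modulus on $\Delta_i$ is at most $1+R$. This proves (c). On $\{|Z|_\infty\leq1/4\}$, we have
\[
|1-f_i|\leq4^{-q^3}R^{2q^2}\leq1/2,
\]
since $\log R=o(q)$. This proves (d). Finally, (e) follows from the bound $|1-f_i|\leq(2+|Z|_\infty)^{q^3+q}R^{2q^2}$.

\

\emph{Step 3: Regularization.}

\

Fix a smooth radial probability density $\eta$ supported in the unit ball of $\CC^2$. Put $\eta_j(Z)=e^{4j}\eta(e^jZ)$ and $g_i=\eta_j*\log|f_i|$. We define
\[
v_j=g_0+j^{1/2}\sum_{i=1}^q2^ig_i.
\]
This function is smooth and plurisubharmonic on $\CC^2$.

By (e) and the Cauchy estimates,
\[
|\nabla f_i|\leq\exp\big(C(\log j)^7\big)\leq e^{j/2}\qquad\text{on }\{|Z|_\infty\leq j^5+1\}.
\]
So on a ball of radius $e^{-j}$ centered in $\{|Z|_\infty\leq j^5\}$, the function $f_i$ differs from its value at the center by at most $e^{-j/2}$. Recall that $\log|f_i|$ has the mean value property on balls where $f_i$ has no zero. Therefore, on $\{|Z|_\infty\leq j^5\}$,
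\begin{equation}\label{eq:g}
g_i\leq\log\big(|f_i|+e^{-j/2}\big),\qquad
g_i=\log|f_i|\ \text{ wherever }|f_i|\geq1/2.
\end{equation}

\

\emph{Step 4: Statements (2), (3) and (4).}

\

Statement (2) follows from (d), \eqref{eq:g} and $f_i(p_0)=1$.

By (a) and \eqref{eq:g}, we have $g_m=0$ on $L_i\cap\{|Z|_\infty\leq j^5\}$ for $m>i$. In particular, $v_j=g_0\leq6\log j$ on $L_0\cap\{|Z|_\infty\leq j^5\}$, which is statement (3).

On $\Delta_1$, properties (b), (c) and \eqref{eq:g} give
\[
v_j=g_0+2j^{1/2}g_1\leq-\frac j2+2j^{1/2}\log(4R)\leq-j^{1/2}.
\]
On $\Delta_i$ with $i\geq2$, they give $g_m\leq0$ for all $m<i$, together with $g_{i-1}\leq\log(2R^{-5/2})$ and $g_i\leq\log(4R)$. Hence
\[
v_j\leq j^{1/2}2^{i-1}(g_{i-1}+2g_i)\leq j^{1/2}2^{i-1}\log\big(32R^{-1/2}\big)\leq-j^{1/2}.
\]
At the point $p_{q+1}\in\Delta_q$, we have in addition $g_q\leq-j/2$, by (a) and \eqref{eq:g}. Thus $v_j(p_{q+1})\leq-2^{q-1}j^{3/2}$. This proves statement (4).

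\

\emph{Step 5: Statements (5) and (6).}

\

Statement (5) follows from (e), since $q^3\leq(\log j)^6$.

Let $K=\{|Z|_\infty<r\}$ with $r\geq1$. As $f_i=1$ at the center of $K$, the sub-mean value inequality gives $\int_K\log|f_i|\geq0$. By (e), it follows that
\[
\int_K\big|\log|f_i|\big|\leq2\int_K\log^+|f_i|\lesssim q^3r^4\log(j+r).
\]
The derivatives of $\eta_j$ of order $\nu$ are bounded by $C_\nu e^{(\nu+4)j}$. Taking $r=1+|Z|_\infty$, we find that the derivatives of $v_j$ of order $\nu$ at $Z$ are bounded by
\[
C_\nu e^{(\nu+4)j}\,j^{1/2}2^qq^3\,r^4\log(j+r)\leq C_\nu'e^{(\nu+5)j}r^5.
\]
This is statement (6), and the proof of Lemma \ref{l:block} is complete. \qed

\end{document}
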